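\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ee}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\TV}{\mathrm{TotVar}\,}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{say}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Convergence to the boundary Riemann solver\\ for a general invertible viscosity matrix}
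\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the parabolic problem
$$
\left\{\begin{array}{l}
E(u)u_t+A(u,\ee u_x)u_x=\ee B(u)u_{xx},\qquad u\in\R^N,\\
u(t,0)=u_b(t),\qquad u(0,x)=u_0(x),
\end{array}\right.
$$
where the first order part is symmetric and strictly hyperbolic and $B$ is any positive definite matrix. For constant data, Bianchini and Spinolo described the limit $\ee\to0^+$ under the assumption that it exists and that the solutions obey uniform estimates.

Here convergence is proved. For data with small total variation, regular at the scale $\ee$, we obtain bounds on the total variation and $L^1$ stability, uniformly in $\ee$ and in time. The whole family converges, and for constant data the limit is the boundary Riemann solver of Bianchini and Spinolo.

The viscosity need not commute with the convection matrix, and the boundary may be characteristic. Neither conservation form nor genuine nonlinearity is required.
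\end{abstract}

\section{Introduction}

This paper deals with the limit $\ee\to0^+$ of
\begin{equation}\label{e:main}
\left\{\begin{array}{l}
E(u^\ee)u^\ee_t+A(u^\ee,\ee u^\ee_x)u^\ee_x=\ee B(u^\ee)u^\ee_{xx},\qquad t,x>0,\\
u^\ee(t,0)=u_b(t),\\
u^\ee(0,x)=u_0(x).
\end{array}\right.
\end{equation}
A system $v_t+f(v)_x=\ee(\tilde B(v)v_x)_x$ with a strictly convex, strictly dissipative entropy takes this form in the entropy variables, with $A$ affine in its second argument.

For constant data $\bar u_b$, $\bar u_0$, Bianchini and Spinolo \cite{BS} constructed a self-similar function, made of a fan of waves joined to $\bar u_b$ by a boundary layer. Their Theorems 3.1 and 3.2 identify it with the limit of \eqref{e:main} when $B$ is invertible. These theorems are conditional: Hypotheses 4, 6 and 7 of \cite{BS} postulate a uniform bound on the total variation, convergence, $L^1$ stability and finite propagation speed.

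We keep only the structural hypotheses of \cite{BS} and prove three results.
\begin{enumerate}
\item If $u_0$ and $u_b$ have small total variation and are regular at the scale $\ee$, then $u^\ee$ exists for all times. Its total variation is bounded and it is $L^1$ stable, uniformly in $\ee$ and $t$ (Theorem \ref{t:bv}).
\item As $\ee\to0^+$, the whole family converges to a trajectory of a Lipschitz semigroup, defined for all initial and boundary data with small total variation (Theorem \ref{t:conv}).
\item For constant data, the limit is the function constructed in \cite{BS} (Theorem \ref{t:riemann}).
\end{enumerate}

Two features of these results should be stressed. The first is that no relation between $A$ and $B$ is imposed. Uniform bounds on the total variation were obtained by Bianchini and Bressan \cite{BB} for the Cauchy problem with viscosity $\ee u_{xx}$, and general viscosity matrices are proposed there as an open problem. Haspot and Jana \cite{HJ} extended the bounds, again for the Cauchy problem, to viscosity matrices that commute with the convection matrix. As far as we know, without commutation our estimates are new even when there is no boundary (Remark \ref{r:cauchy}).

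The second is that the boundary may be characteristic. For the viscosity $\ee u_{xx}$, boundaries were treated by Ancona and Bianchini \cite{AB} and, for triangular systems, by Spinolo \cite{Sp}. The general case cannot be reduced to that one, because the limit depends on $B$ \cite{Gi}. Ancona, Marson and Spinolo \cite{AMS} construct by front tracking solutions that satisfy the boundary condition induced by a general viscosity, and they record the convergence of the viscous approximation as open.

Our results have two limitations. The singular viscosity matrices of \cite[Section 4]{BS} are not covered. Moreover, general $BV$ data are first regularized at the scale $\ee$. For constant data no regularization is needed if $A$ is affine in its second argument, in particular in the conservative case.

\subsection{Overview of the paper}

\subsubsection{Section \ref{s:hyp}: hypotheses}
Section \ref{s:hyp} contains the two structural hypotheses and defines the classes of data.

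\subsubsection{Section \ref{s:est}: the uniform estimates}
Take $\ee=1$ and write the equation as $u_t+Mu_x=0$, with $M=E^{-1}(A-B\partial_x)$. The gradient $h$ of a travelling wave with speed $\sigma$ satisfies
$$Mh=\sigma h,\qquad h_t+\sigma h_x=0.$$
We show that a general solution of $h_t+(Mh)_x=0$ splits into $N$ pieces that satisfy the same two equations, up to errors integrable in space and time. The price is that each piece is the first entry of a sequence, and that $\sigma$ is replaced by a constant operator on $\ell^2$, close to a characteristic speed. For such sequences the $\ell^2$ norm satisfies a scalar conservation inequality, whatever $B$ is. This takes the place of the maximum principle.

The splitting requires that $M$ almost commute with the evolution. The commutator is a sum of interaction terms, and these are controlled by the splitting itself, so the argument closes for small data. The terms localized at the boundary are estimated by compactness and a Liouville theorem.

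\subsubsection{Section \ref{s:lim}: the hyperbolic limit}
Travelling waves and boundary layers are exact solutions. By stability and finite propagation speed, they determine every limit with Riemann data. The Riemann problems then determine the limit for general data.

\subsection{Further references}
Several ingredients come from earlier work. The decomposition along travelling profiles is due to \cite{BB}. Our Lemmas \ref{l:length} and \ref{l:area} are versions, for sequences, of the length and area estimates of \cite{BB} and of Glimm's interaction potential \cite{Gl}. The uniqueness argument in Section \ref{s:lim} follows \cite{Br,BB}, and the comparison with exact profiles is suggested in \cite{BS}. The energy argument for steady solutions goes back to \cite{Gi,BSZ}, and Lemma \ref{l:smooth} is in the spirit of \cite{LZ}. We have not met elsewhere the use of an operator valued speed.

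For smooth limits, convergence with general viscosities is studied in \cite{Gi,GG,Ro}. The construction of \cite{BS} was extended to further singular viscosities in \cite{BS2}. For the barotropic Navier--Stokes equations, convergence to small $BV$ solutions was proved by relative entropy methods in \cite{CKV} on the line and in \cite{MV} for subsonic outflow. See \cite{HKLO} for the stability of an inflow wave pattern of the Navier--Stokes--Fourier system. These results concern singular viscosities and are not contained in ours.

\section{Hypotheses}\label{s:hyp}

\subsection{The hypotheses on the system}
Fix $u_*\in\R^N$. The matrices $E(u)$, $B(u)$, $A(u,p)$ are smooth near $u=u_*$, $p=0$. We assume Hypotheses 1 and 3 of \cite{BS}.

\begin{hyp}\label{h:sym}
$E(u)$ is symmetric and positive definite, $A(u,0)$ is symmetric, and $\langle B(u)\xi,\xi\rangle>0$ for every $\xi\ne0$.
\end{hyp}

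\begin{hyp}\label{h:hyp}
$E^{-1}(u_*)A(u_*,0)$ has distinct eigenvalues $\lambda_1<\dots<\lambda_N$.
\end{hyp}

One of the $\lambda_i$ may vanish. Taking $E(u_*)^{1/2}(u-u_*)$ as the unknown, we assume $u_*=0$ and $E(0)=I$. We set
$$a=E^{-1}A,\qquad b=E^{-1}B,\qquad a_0=a(0,0),\qquad b_0=b(0).$$
Thus $b_0$ is positive definite and $a_0$ is symmetric, with orthonormal eigenvectors $r_i$.

\subsection{The data}
We merge the data into one function $d$ on $\R$, by setting $d(x)=u_0(x)$ and $d(-t)=u_b(t)$ for $x,t>0$. For continuous $d$, let
$$V_\ee(d)=\sum_{j=1}^3\ee^{j-1}\Big(\|u_0^{(j)}\|_{L^1(\R_+)}+\|u_b^{(j)}\|_{L^1(\R_+)}\Big).$$
We use the convex sets
$$\cD_\ee(\delta)=\{d:\ \sup|d|+V_\ee(d)\le\delta\},\qquad \cD(\delta)=\{d:\ \sup|d|+\TV d\le\delta\}.$$
If $d_\ee$ is the mollification of $d$ at the scale $\ee$ by a fixed compactly supported kernel, then $V_\ee(d_\ee)\le C\,\TV d$.

We write $\|\cdot\|_1$ for the $L^1$ norm in one variable, and $|f|_j=\sum_{l\le j}|\partial_x^lf|$ pointwise.

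\section{Uniform estimates on the parabolic approximation}\label{s:est}

By scaling, we take $\ee=1$ until Theorem \ref{t:bv}. Fix $d\in\cD_1(\delta)$ and put $V=V_1(d)$. Solutions are understood in the parabolic H\"older space $C^{3/2}$, in which $u$ and $u_x$ are bounded and H\"older continuous. Let $u$ be a solution on $[0,\tau]\times\R_+$, with $\tau\ge4$, and let $\eta=\eta(\tau)$ be its $C^{3/2}$ norm. We always assume that $\eta$ is small, and we write $v=u_x$, $w=u_t$. No constant depends on $\tau$.

\subsection{Preliminary results}

\subsubsection{Estimates on short time intervals}
The equation reads $u_t=(b\,u_x)_x-(a+Db\,u_x)u_x$. Hence $u$, the difference of two solutions, and the solutions of the equation linearized at $u$ all satisfy systems of the form
\begin{equation}\label{e:lin}
h_t=(c_0h_x+c_1h)_x+c_2h_x+c_3h+g,
\end{equation}
with $c_0$ close to $b_0$ and coefficients bounded in $C^{1/2}$. We use the classical theory of such systems on bounded time intervals: solvability, local and global Schauder estimates, and Gaussian bounds for the Green matrix and its derivative in $x$ (see \cite{LSU,Sch,CDK}).

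Let $h_b=h(\cdot,0)$, let $\omega(x)>0$ satisfy $|\omega'|\le\omega$, and let $0\le t-s\le4$. Then
\begin{multline}\label{e:short}
\|\omega h(t)\|_1+\int_s^t\|\omega h_x\|_1\\
\le C\Big(\|\omega h(s)\|_1+\int_s^t\|\omega g\|_1+\omega(0)\sup_{[s,t]}|h_b|+\omega(0)\int_s^t|h_b'|\Big).
\end{multline}
For $h_b=0$ this follows from the Gaussian bounds. The contribution of $h_b$ is handled by subtracting $h_b(t)e^{-2x}$ and using the energy estimate for $e^{3x/2}h$.

By a \emph{variation} we mean a solution $h$ of the linearized equation that is in $C^{3/2}$ away from $t=0$ and satisfies
$$\cI(h):=\sup_{0<t\le4}\|h(t)\|_1+\|h_b\|_{W^{1,1}(0,\tau)}<\infty .$$

\begin{lem}\label{l:local}
If $\delta$ is small, there is a unique solution on $[0,4]$, and $\eta(4)\le C\delta$. If $\eta(\tau)$ is small, the solution extends to $[0,\tau+1]$, depends differentiably on $d$, and satisfies
$$\eta(\tau)\le C\big(\sup_{t\le\tau}|u|+\delta\big),\qquad \eta(\tau+1)\le C(\eta(\tau)+\delta).$$
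Each derivative of $u$ is $O(\eta)$ on $\{t,x\ge1/4\}$. Finally, $w$ is a variation and $\cI(w)\le CV$.
\end{lem}

\begin{proof}
Existence, extension and dependence on $d$ follow from the implicit function theorem in $C^{3/2}$, and uniqueness from the linear equation for the difference. The bounds on $u$ are Schauder estimates.

The function $u-u_0$ solves a system \eqref{e:lin} with $\|g(t)\|_1\le CV$, and $|u_b'|\le CV$. So \eqref{e:short} gives $\|u(s)-u_0\|_1\le CVs$. Now apply \eqref{e:short} and the local Schauder estimates to $(u(t+s)-u(t))/s$, and let $s\to0$.
\end{proof}

Since $v_t=w_x$, it follows that $v(t)\in L^1$ for all $t$, and that $\|v(t)\|_1\le CV$ for $t\le4$.

\subsubsection{A smoothing operator}
Fix a smooth $\varphi:\R\to[0,1]$ with $\varphi=0$ on $(-\infty,1]$ and $\varphi=1$ on $[2,\infty)$. On $\Sigma=(-\infty,\tau]\times\R$ define
$$\tilde u=\varphi(2t)\varphi(2x)u,\qquad M=a(\tilde u,\tilde u_x)-b(\tilde u)\partial_x,\qquad \cL h=h_t+(Mh)_x.$$
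The coefficients of $M$ differ from those of $M_0=a_0-b_0\partial_x$ by $O(\eta)$ in every $C^j$ norm. Since $b$ is invertible, $\partial_x^j$ is a combination of $I,M,\dots,M^j$ with bounded matrix coefficients.

We denote by $\|\cdot\|$ the norm of $L^1(\Sigma)$ and by $\|\cdot\|_+$ that of $L^1(\Sigma\cap\{x>0\})$. Let $X$ be the space of smooth functions on $\Sigma$ that vanish for $t\le0$ and lie in $L^\infty_tL^1_x$ with all their derivatives.

Let $T\ge4$, to be fixed later. A weight $\omega(x)>0$ is \emph{slow} if $|\omega'|\le\omega/T$. Let $U(t,s)$ be the evolution operator of $\cL$ on the line, and set
$$(\cJ h)(t)=U(t,t-T)h(t-T).$$
Direct differentiation and Duhamel's formula give
$$\cL\cJ h=\cJ\cL h,\qquad (h-\cJ h)(t)=\int_{t-T}^tU(t,s)\cL h(s)\,ds.$$
In $L^1$ with a slow weight, and for $t-s\le T$, the operator $U(t,s)$ gains one derivative at the cost of a factor $C_T(t-s)^{-1/2}$. Therefore, for $h\in X$ and each fixed $j$,
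\begin{equation}\label{e:J}
\big\|\omega|\cJ h(t)|_j\big\|_1\le C_T\|\omega h(t-T)\|_1,\qquad
\big\|\omega|h-\cJ h|_{j+1}\big\|\le C_T\big\|\omega|\cL h|_j\big\|.
\end{equation}

\begin{lem}\label{l:smooth}
Let $P(\zeta)=\prod_i(\zeta-\lambda_i)$. There is $C_0$, independent of $T$, such that for every slow weight
$$\|\omega P(M)U(t,t-T)f\|_1\le(C_0T^{-1/2}+C_T\eta)\|\omega f\|_1.$$
\end{lem}

\begin{proof}
By Duhamel's formula and the Gaussian bounds, replacing $M$ by $M_0$ in $P(M)$ and in $U$ produces an error $C_T\eta\|\omega f\|_1$. Since $P(a_0)=0$, the operator $P(M_0)$ has no term of order zero. So it suffices to prove that
$$\int e^{|x|/T}|\partial_x^jK|\,dx\le CT^{-j/2},\qquad \hat K(\xi)=\exp\big(-T(\mathrm i\xi a_0+\xi^2b_0)\big),$$
with $C$ independent of $T$.

On $\mathrm{Im}\,\xi=\pm1$ we have $|\hat K|\le e^{CT-cT|\xi|^2}$. Hence $|\partial_x^jK|\le Ce^{CT-|x|}$, and the region $|x|\ge C'T$ contributes $O(e^{-T})$ if $C'$ is large. On $|x|\le C'T$ the weight is bounded.

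For real $\xi$ we have $|\hat K|\le e^{-cT\xi^2}$, so the frequencies away from $0$ contribute $O(Te^{-cT})$. Near $0$, Hypothesis \ref{h:hyp} gives
$$\hat K=\sum_le^{-\mathrm i\lambda_lT\xi}e^{-T\xi^2\mu_l(\xi)}\pi_l(\xi),$$
with $\pi_l$, $\mu_l$ smooth and $\mu_l(0)=\langle b_0r_l,r_l\rangle>0$. Multiply one term by $\xi^j$ and by a cutoff, and drop the factor $e^{-\mathrm i\lambda_lT\xi}$, which is a translation. The result $F$ satisfies $\|F\|_{L^2}\|F'\|_{L^2}\le CT^{-j}$. We conclude by Carlson's inequality $\|\check F\|_1^2\le C\|F\|_{L^2}\|F'\|_{L^2}$.
\end{proof}

\subsubsection{Travelling profiles with an operator valued speed}
For real $\lambda$, the matrix $b_0^{-1}(a_0-\lambda)$ has no nonzero imaginary eigenvalue. Indeed, if $(a_0-\lambda)\xi=\mathrm i\mu b_0\xi$, the imaginary part of the product with $\bar\xi$ gives $\mu\,\mathrm{Re}(\bar\xi^{\,T}b_0\xi)=0$. Fix $\nu>0$ such that $|\mathrm{Re}\,\mu|>4\nu$ for all the nonzero eigenvalues $\mu$ of these matrices, when $\lambda\in\{0,\lambda_1,\dots,\lambda_N\}$. Set
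$$m_i=\langle b_0r_i,r_i\rangle^{-1}>0,\qquad l_i=m_i\,r_i^Tb_0 .$$
Then $l_ir_i=1$, and $l_i$, $r_i$ are left and right null vectors of $b_0^{-1}(a_0-\lambda_i)$. So this matrix leaves $\ker l_i$ invariant and is hyperbolic on it.

Let $\ell^2$ be the space of real square summable sequences $(k_n)_{n\ge0}$. Bold letters denote functions with values in $\R^N\otimes\ell^2$. Matrices and $M$ act on the first factor, so they commute with constant operators on $\ell^2$. The symbol $(\cdot)_0$ denotes the entry of index $0$. Holomorphic functions of an operator are defined by power series.

\begin{lem}\label{l:ode}
There is $\varrho>0$ with the following property. For $\eta$ small, there are uniformly bounded functions $R_i(t,x;\zeta)\in\mathbb C^N$ and $p_i(t,x;\zeta)\in\mathbb C$, holomorphic in $|\zeta-\lambda_i|<\varrho$ and real for real $\zeta$, such that:
\begin{enumerate}
\item $R_i=R_i^0(\zeta)+O(\eta)$ and $p_i=p_i^0(\zeta)+O(\eta)$. Here $R_i^0(\lambda_i)=r_i$, the only zero of $p_i^0$ is $\lambda_i$, and $(p_i^0)'(\lambda_i)=-m_i$.
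\item Let $S$ be an operator on $\ell^2$ with $\|S-\lambda_i\|\le\varrho/2$. At a fixed time, let $\bh=O(e^{\nu|x|})$ on $\R$, and set $\be=(M-S)\bh$, $k=l_i\bh$. Then
$$|\bh-R_i(S)k|+|k_x-p_i(S)k|\le C\big(|\be|+e^{-2\nu|\cdot|}*|\be|\big).$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $c_{jl}(t,x;\zeta)$ be the blocks of $b^{-1}(a-\zeta)$ in the splitting $\R r_i\oplus\ker l_i$. Then $c_{11}=-m_i(\zeta-\lambda_i)+O(\eta)$. Up to $O(\eta+|\zeta-\lambda_i|)$, the blocks $c_{12}$, $c_{21}$ vanish and $c_{22}$ is a constant hyperbolic matrix.

Using the Green function of that matrix and the contraction principle, we find a unique small bounded solution on $\R$ of
$$\rho_x=c_{21}+c_{22}\rho-\rho(c_{11}+c_{12}\rho).$$
It is holomorphic in $\zeta$. It equals $\rho^0(\zeta)+O(\eta)$, where $\rho^0=O(|\zeta-\lambda_i|)$ is the constant solution that corresponds to $M_0$. Set $R_i=r_i+\rho$ and $p_i=c_{11}+c_{12}\rho$. This gives the first point.

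For the second point, put $\mathbf z=\bh-R_i(S)k$. With all the coefficients evaluated at $\zeta=S$,
$$\mathbf z_x=(c_{22}-\rho c_{12})\mathbf z+O(|\be|),\qquad k_x=p_ik+c_{12}\mathbf z+O(|\be|).$$
If $\varrho$ and $\eta$ are small, a Neumann series shows that the first equation has a Green function $O(e^{-2\nu|x-y|})$, and that its solutions are unique in the class $O(e^{\nu|x|})$. The estimate follows.
\end{proof}

For small $z$, write $P(\zeta)-z=\prod_i(\zeta-\zeta_i(z))$, where $\zeta_i$ is holomorphic, $\zeta_i(0)=\lambda_i$ and $\zeta_i'(0)\neq0$. Let $(Zk)_n=k_{n+1}$ be the shift on $\ell^2$. For a small $\theta>0$, define
$$S_i=\zeta_i(\theta Z).$$
These operators commute, and
\begin{equation}\label{e:factor}
P(M)-\theta Z=\prod_i(M-S_i),\qquad \|S_i-\lambda_i\|\le C_1\theta .
\end{equation}
If $\lambda_i\ne0$, then $S_i$ is invertible. If $\lambda_i=0$, then $S_i$ is $Z$ times an invertible function of $Z$.

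\subsection{Wave packets and their interactions}
Let $S$ be a bounded operator on a real Hilbert space. For $k\neq0$, put
\begin{equation}\label{e:sigma}
\sigma=\frac{\langle Sk,k\rangle}{|k|^2},\qquad e=Sk-\sigma k,\qquad q_S(k)=\sigma|k|,\qquad D_S(k)=\frac{|e|^2}{|k|}.
\end{equation}
We set $q_S(0)=D_S(0)=0$.

\begin{lem}\label{l:length}
Let $\theta$ and $\eta$ be small, and let $\|S-\lambda_i\|\le8C_1\theta$. If $k$ is a $C^1$ function of $x$, then wherever $k\ne0$,
$$\partial_xq_S(k)+\frac{m_i}2D_S(k)\le\Big\langle Sk_x,\frac k{|k|}\Big\rangle+|k_x-p_i(S)k|.$$
\end{lem}

\begin{proof}
Differentiation gives $\partial_xq_S(k)=(\langle Sk_x,k\rangle+\langle e,k_x\rangle)/|k|$. Write $p_i(S)=p_i(\sigma)+Q(S-\sigma)$, where the divided difference $Q$ equals $-m_i+O(\theta+\eta)$. Since $e\perp k$,
$$\langle e,p_i(S)k\rangle=\langle e,Qe\rangle\le-\frac{m_i}2|e|^2.$$
It remains to note that $|e|\le|k|$.
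\end{proof}

We now fix the constants. First we fix $\theta$ so small that Lemma \ref{l:length} holds and that $8C_1\theta$ is small compared with $\varrho$, with the nonzero $|\lambda_i|$ and with the gaps between the $\lambda_i$. Then we fix $T\ge\max\{4,2/\nu\}$ with $C_0T^{-1/2}\le\theta/8$. From now on, constants and smallness conditions may depend on $\theta$ and $T$.

\begin{say}
An \emph{$i$-packet} is a smooth function $k:[0,\tau]\times[0,\infty)\to\ell^2$ that vanishes at $t=0$ and is integrable with its first derivatives. Its \emph{defect} and \emph{strength} are
$$\cE[k]=|k_t+S_ik_x|+|k_x-p_i(S_i)k|,\qquad [k]=\|\cE[k]\|_++\int_0^\tau|S_ik(t,0)|\,dt.$$
\end{say}

The functions $|k|$ and $q_S(k)$ are Lipschitz in $k$, so their derivatives vanish a.e.\ on $\{k=0\}$. Dropping the index $S_i$, Lemma \ref{l:length} gives, a.e.,
\begin{equation}\label{e:balance}
|k|_t+q(k)_x+\frac{m_i}2D(k)\le\cE[k].
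\end{equation}
In particular,
\begin{equation}\label{e:mass}
\sup_t\|k(t)\|_1+\|D(k)\|_+\le C[k].
\end{equation}

On $\ell^2\otimes\ell^2$ we write $S^{(1)}=S_i\otimes I$, $S^{(2)}=I\otimes S_i$ and $k\wedge k'=k\otimes k'-k'\otimes k$.

\begin{lem}\label{l:area}
Let $k$ be an $i$-packet and $k'$ a $j$-packet.
\begin{enumerate}
\item If $i\ne j$, then $\big\||k|\,|k'|\big\|_+\le C[k][k']$.
\item Let $i=j$. If $F(t,x;\zeta_1,\zeta_2)$ is holomorphic and bounded by $1$ for $|\zeta_1-\lambda_i|,|\zeta_2-\lambda_i|<\varrho$, then
$$\big\|\big(F(S^{(1)},S^{(2)})\,k\wedge k'\big)_{00}\big\|_+\le C[k][k'].$$
\end{enumerate}
\end{lem}

\begin{proof}
For the first point let $i>j$, and differentiate $\iint_{0<x<y}|k(t,x)||k'(t,y)|\,dx\,dy$ using \eqref{e:balance}. The diagonal contributes
$$-\int\big(q(k)|k'|-|k|q(k')\big)dx\le-c\int|k||k'|\,dx.$$
By \eqref{e:mass}, the defects and the flux at $x=0$ contribute at most $C[k][k']$ after integration in time. This proves the first point. The second takes three steps.
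\begin{enumerate}
\item {\sl A change of coordinates.} Let $\alpha=C_1\theta$. For $\Phi\in\ell^2\otimes\ell^2$ define
$$(\Gamma\Phi)_{mn}=(4\alpha)^{-m-n}\Big((S^{(1)}+S^{(2)}-2\lambda_i)^m(S^{(1)}-S^{(2)})^n\Phi\Big)_{00}.$$
This entry is at most $2^{-m-n}|\Phi|$ in modulus, so $\Gamma$ is bounded on $\ell^2\otimes\ell^2$. If $Z_1$, $Z_2$ are the shifts in $m$ and $n$, then
$$\Gamma S^{(1)}=\hat S_1\Gamma,\qquad \Gamma S^{(2)}=\hat S_2\Gamma,\qquad \hat S_{1,2}=\lambda_i+2\alpha(Z_1\pm Z_2).$$
Put
$$\Psi(t,x,y)=\Gamma\big(k(t,x)\otimes k'(t,y)-k'(t,x)\otimes k(t,y)\big).$$
The quantity to be estimated is $(F(\hat S_1,\hat S_2)\Psi(t,x,x))_{00}$. So it suffices to bound $\iint|\Psi(t,x,x)|\,dx\,dt$. By \eqref{e:mass}, the three functions
$$\Psi_t+\hat S_1\Psi_x+\hat S_2\Psi_y,\qquad \Psi_x-p_i(t,x;\hat S_1)\Psi,\qquad \Psi_y-p_i(t,y;\hat S_2)\Psi$$
have $L^1$ norm at most $C[k][k']$ in $(t,x,y)$.

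\item {\sl A modified norm.} Introduce the Hilbert norm
$$|\Psi|_*^2=\sum_{m,n}\big(\Psi_{m,2n}^2+\Psi_{m,2n}\Psi_{m,2n+1}+\Psi_{m,2n+1}^2\big),$$
which lies between $\frac12|\Psi|^2$ and $\frac32|\Psi|^2$. In this norm $\|\hat S_l-\lambda_i\|\le8\alpha$. Let $q_l=q_{\hat S_l}(\Psi)$, computed with the new scalar product. Lemma \ref{l:length}, applied in $x$ and in $y$, gives
\begin{equation}\label{e:two}
\partial_t|\Psi|_*+\partial_xq_1+\partial_yq_2\le G,\qquad \iiint|G|\le C[k][k'].
\end{equation}

\item {\sl The flux through the diagonal.} Exchanging the factors of $\ell^2\otimes\ell^2$ changes the sign of $k\wedge k'$ and of $S^{(1)}-S^{(2)}$. It preserves $S^{(1)}+S^{(2)}$ and the entry $00$. Hence on $x=y$ we have $\Psi_{mn}=0$ for every even $n$. There, $|\Psi|_*=|\Psi|$ and $\langle Z_2\Psi,\Psi\rangle_*=\frac12|\Psi|^2$, so that
$$q_1-q_2=2\alpha|\Psi|\qquad\text{on }x=y .$$
On $x=0$,
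$$|q_1|\le C\big(|S_ik(t,0)||k'(t,y)|+|S_ik'(t,0)||k(t,y)|\big).$$
Integrating \eqref{e:two} over $0<x<y$, $0<t<\tau$, we get $2\alpha\iint|\Psi(t,x,x)|\le C[k][k']$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Decomposition into wave packets}

\subsubsection{Functions on the whole line}
On $X$ we use the norms
$$\|h\|_X=\|\cL h\|+\|e^{-|x|/T}h\|,\qquad \|h\|_Y=\|h\|_X+\big\||\cL h|_N\big\|.$$
Let $\kappa=\kappa(\tau)$ be the least constant such that
\begin{equation}\label{e:kappa}
\big\|[\cL,M^j]\cJ h\big\|\le\kappa\|h\|_X\qquad\text{for all }h\in X,\ 1\le j\le N.
\end{equation}
For the moment we assume that $\kappa$ is small. This is proved in Section \ref{ss:end}.

\begin{pro}\label{p:lift}
Let $\eta$ and $\kappa$ be small. For each $h\in X$ there are $\bh_1,\dots,\bh_N$ and a function $\cR\ge0$ on $\Sigma$ with the following properties. We have $\cJ h=\sum_i(\bh_i)_0$ and, with $k_i=l_i\bh_i$,
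\begin{gather}
|\partial_t\bh_i+S_i\partial_x\bh_i|+|(M-S_i)\bh_i|+\cE[k_i]\le\cR,\label{e:lift1}\\
\Big|M^j\cJ h-\sum_i\big(S_i^jR_i(S_i)k_i\big)_0\Big|\le\cR,\qquad0\le j\le N+1.\label{e:lift2}
\end{gather}
For every slow weight $\omega\le1$,
\begin{equation}\label{e:lift3}
\|\omega\cR\|\le C\big(\|\omega\cL h\|+\kappa\|h\|_X\big).
\end{equation}
Moreover,
\begin{equation}\label{e:lift4}
\sup_t\|h(t)\|_1+\sup|k_i|+\int_0^\tau|k_i(t,0)|\,dt+[k_i]\le C\|h\|_X.
\end{equation}
\end{pro}

\begin{proof}
We say that a function is an \emph{error} if it satisfies the bound \eqref{e:lift3}.
\begin{enumerate}
\item {\sl The sequence.} Let $\mathcal K=\theta^{-1}P(M)\cJ$ and $y^n=\mathcal K^nh$. Since $y^n$ vanishes for $t\le nT$, only finitely many $y^n$ are nonzero. By Lemma \ref{l:smooth}, $\mathcal K$ has norm at most $1/4$ for every slow weight. Also,
$$\cL y^{n+1}=\mathcal K\cL y^n+\theta^{-1}[\cL,P(M)]\cJ y^n.$$
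Thus \eqref{e:kappa} gives first $\|y^n\|_X\le2^{-n}\|h\|_X$, and then
$$\|\omega\cL y^{n+1}\|\le\tfrac14\|\omega\cL y^n\|+C\kappa2^{-n}\|h\|_X.$$
Hence $\sum_n|\cL y^n|$ is an error. Define
$$\bh=(\cJ y^n)_{n\ge0},\qquad \be=(P(M)-\theta Z)\bh=\theta\,(y^{n+1}-\cJ y^{n+1})_{n\ge0}.$$
By \eqref{e:J}, $|\be|_1$ is an error. So is $\cL M^j\bh$ for $j\le N$, because its entries are $M^j\cJ\cL y^n+[\cL,M^j]\cJ y^n$.

\item {\sl Separation of the families.} Let
$$\Pi_i(\zeta)=\prod_{j\ne i}(\zeta-S_j)(S_i-S_j)^{-1},\qquad \bh_i=\Pi_i(M)\bh.$$
By Lagrange interpolation,
$$\zeta^j-\sum_iS_i^j\Pi_i(\zeta)=Q_j(\zeta)(P(\zeta)-\theta Z),$$
where $Q_j=0$ for $j<N$, and $Q_j$ is a polynomial of degree $j-N$ otherwise. Therefore $\bh=\sum_i\bh_i$, and $M^j\bh-\sum_iS_i^j\bh_i$ is an error for $j\le N+1$.

By \eqref{e:factor}, $(M-S_i)\bh_i$ is a constant operator applied to $\be$. So this function and
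$$\partial_t\bh_i+S_i\partial_x\bh_i=\cL\bh_i-\partial_x(M-S_i)\bh_i$$
are errors. Convolution with $e^{-2\nu|\cdot|}$ preserves errors. Hence Lemma \ref{l:ode} gives \eqref{e:lift1}--\eqref{e:lift3}.

\item {\sl Proof of \eqref{e:lift4}.} Inequality \eqref{e:balance} holds for $k_i$ on the whole line, so $\|k_i(t)\|_{L^1(\R)}\le C\|h\|_X$. With \eqref{e:lift2} and \eqref{e:J}, this gives $\int_{t-1}^t\|h\|_1\le C\|h\|_X$. Duhamel's formula then bounds $\|h(t)\|_1$.

By \eqref{e:J} and the embedding $W^{1,1}\subset L^\infty$,
$$|k_i(t,x)|\le C\sum_n\int e^{-|x-x'|/T}|y^n(t-T,x')|\,dx'.$$
Since $\sup_t\|y^n\|_1\le4^{-n}\sup_t\|h\|_1$, this bounds $\sup|k_i|$. Since $\|y^n\|_X\le2^{-n}\|h\|_X$, it also bounds $\int|k_i(t,0)|\,dt$, and hence $[k_i]$.\qedhere
\end{enumerate}
\end{proof}

\subsubsection{The gradient of the solution}
Let $\chi=\varphi(t-1)\varphi(x-1)$. For a variation $h$ we have $\chi h\in X$, and we set
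$$\cN(h)=\|e^{-x/T}h\|_+ .$$
By \eqref{e:short} and the interior estimates, for each fixed $j$,
\begin{equation}\label{e:int}
\begin{gathered}
\|e^{-x/T}h_x\|_+\le C(\cN(h)+\cI(h)),\\
\iint_{t,x\ge1/2}e^{-x/T}|h|_j\le C\cN(h),\qquad \int_{1/2}^4\int_{1/2}^\infty|h|_j\le C\cI(h).
\end{gathered}
\end{equation}

Proposition \ref{p:lift} is of no direct use for $v$, since a boundary layer is not integrable in time. We obtain a decomposition of $v$ from that of $w$. Put
$$\cW=V+\cN(w)+\|\chi w\|_Y,\qquad \cV=\eta+\cW.$$

\begin{lem}\label{l:grad}
Let $\eta$ and $\kappa$ be small. There is a function $v^\sharp$ on $\Sigma$ with
$$|v^\sharp|_{N+1}\le C\eta e^{-\nu x},\qquad \sup_t\|v^\sharp(t)\|_{L^1(\R_+)}\le C\cW,$$
such that $\hat v=\chi v+v^\sharp$ satisfies $M\hat v=-\chi w$. There are also $i$-packets $k_i^v$ such that, for $0\le j\le N+1$,
\begin{equation}\label{e:grad}
\sum_i[k_i^v]+\Big\|M^j\hat v-\sum_i\big(S_i^jR_i(S_i)k_i^v\big)_0\Big\|_+\le C\cW.
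\end{equation}
\end{lem}

\begin{proof}
\begin{enumerate}
\item {\sl The correction $v^\sharp$.} For $\nu/2\le\mu\le\nu$ and $1\le p\le\infty$, the operator $\partial_x-b_0^{-1}a_0$ is invertible on $e^{-\mu x}L^p(\R)$, and the kernel of the inverse does not depend on $\mu$ or $p$. By a Neumann series, the same holds for $M$. Since $M(\chi v)=-\chi w-b\chi_xv$, we take
$$v^\sharp=M^{-1}(b\chi_xv).$$
The pointwise bound follows, the derivatives being recovered from the equation.

We have $v^\sharp=0$ for $t\le2$, and $Mv^\sharp_t=(b\chi_xv)_t-M_tv^\sharp$. The right hand side is supported in $\{t\ge2,\ x\ge1/2\}$ and is bounded by $Ce^{-\nu x}(|w|_1+|v|\mathbf 1_{t\le3})$. By \eqref{e:int}, $\|e^{\nu x/2}v_t^\sharp\|\le C\cW$. This gives the $L^1$ bound on $v^\sharp(t)$, and also
\begin{equation}\label{e:vt}
\|\hat v_t-(\chi w)_x\|_+=\|\chi_tv-\chi_xw+v_t^\sharp\|_+\le C\cW.
\end{equation}

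\item {\sl The packets.} Let $\bw_i$ be given by Proposition \ref{p:lift} for $\chi w$. Choose $\bv_i$ with $S_i\bv_i=-\bw_i$. If $\lambda_i\ne0$, this determines $\bv_i$. If $\lambda_i=0$, it determines $Z\bv_i$, and we choose $(\bv_i)_0$ so that $\sum_l(\bv_l)_0=\hat v$. Put
$$\be_i=(M-S_i)\bv_i,\qquad \mathbf g_i=\partial_t\bv_i+S_i\partial_x\bv_i.$$
We claim that $\|\be_i\|+\|\mathbf g_i\|_+\le C\cW$. By \eqref{e:lift1}, only the entries of index $0$ of a family with $\lambda_i=0$ need to be checked. These are controlled by \eqref{e:J}, \eqref{e:vt} and the identities
$$\sum_l(\be_l)_0=\cJ(\chi w)-\chi w,\qquad \sum_l(\mathbf g_l)_0=\hat v_t-\partial_x\cJ(\chi w).$$

Let $k_i^v=l_i\bv_i$. Since $\bv_i=O(e^{\nu|x|})$, Lemma \ref{l:ode} bounds $\|\cE[k_i^v]\|_+$ and $\|\bv_i-R_i(S_i)k_i^v\|$ by $C\cW$. Since $S_ik_i^v=-l_i\bw_i$, the boundary term in $[k_i^v]$ is bounded by \eqref{e:lift4}.

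\item {\sl Proof of \eqref{e:grad}.} For $j\ge1$, use $M^j\hat v=-M^{j-1}(\chi w)$ together with \eqref{e:lift2} and \eqref{e:J}. For $j=0$, it remains to estimate $z=\hat v-\sum_i(\bv_i)_0$. If some $\lambda_i$ vanishes, then $z=0$. Otherwise $b_0^{-1}a_0$ is hyperbolic and $z=O(e^{\nu|x|})$, so
\[\|z\|\le C\|Mz\|=C\Big\|\cJ(\chi w)-\chi w-\sum_i(\be_i)_0\Big\|\le C\cW.\qedhere\]
\end{enumerate}
\end{proof}

\subsubsection{The source terms}
The derivative of $M$ with respect to $\tilde u$ in the direction $f$ is
$$M'(f)h=(D_ua\,f+D_pa\,f_x)h-(Db\,f)h_x.$$
Direct computation gives
\begin{equation}\label{e:comm}
[\cL,M]h=M'(\tilde u_t)h+M'(\tilde u_x)Mh.
\end{equation}
Linearizing $u_t+Mu_x=0$, we see that on $\{t,x\ge1\}$ every variation satisfies
\begin{equation}\label{e:var}
\cL h=M'(v)h-M'(h)v.
\end{equation}

\begin{lem}\label{l:source}
Let $\eta$ and $\kappa$ be small. Then $\kappa\le C\cV$ and, for every $h\in X$,
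\begin{equation}\label{e:source}
\big\||M'(\hat v)h-M'(h)\hat v|_N\big\|_+\le C\cV\|h\|_Y.
\end{equation}
\end{lem}

\begin{proof}
Let $(f,\Lambda)$ be either $(\cJ h,\|h\|_X)$ or $(h,\|h\|_Y)$. We write $\equiv$ for equality up to a function whose norm $\|\cdot\|_+$ is at most $C\cV\Lambda$. For $j,l\le N+1$ we claim that
\begin{equation}\label{e:prod}
M^j\hat v\otimes M^lf\equiv\sum_i\big(S_i^jR_i(S_i)k_i^v\big)_0\otimes\big(S_i^lR_i(S_i)k_i\big)_0.
\end{equation}
First replace $M^lf$ by its expansion, using \eqref{e:lift2}, \eqref{e:J} and the bound $|M^j\hat v|\le C\eta$ on $x>0$. Then replace $M^j\hat v$, using \eqref{e:grad} and $\sup|k_i|\le C\Lambda$. Finally, discard the products of different families by the first point of Lemma \ref{l:area}. This proves \eqref{e:prod}.

Now apply the second point of Lemma \ref{l:area} to the components of $F=\zeta_1^j\zeta_2^lR_i(\zeta_1)\otimes R_i(\zeta_2)$. We get
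\begin{equation}\label{e:I}
M^j\hat v\otimes M^lf-M^jf\otimes M^l\hat v\equiv0,\qquad j,l\le N+1.
\end{equation}
The function $S_ik_i^v$ is a packet of strength at most $C\cW$, and
$$(S^{(2)}-S^{(1)})(k_i^v\otimes k_i)=S^{(2)}(k_i^v\wedge k_i)+k_i\wedge S_ik_i^v.$$
So the same lemma gives
\begin{equation}\label{e:II}
M^j\hat v\otimes M^{l+1}f-M^{j+1}\hat v\otimes M^lf\equiv0,\qquad j,l\le N.
\end{equation}
When derivatives are expressed through powers of $M$, \eqref{e:I} with $f=h$ gives \eqref{e:source}.

It remains to bound $\kappa$. Take $f=\cJ h$, which vanishes for $t\le4$. For $n\le N$,
$$[\cL,M^n]f=\sum_{m=0}^{n-1}M^{n-1-m}[\cL,M]M^mf,$$
and this vanishes for $x<0$. On $\{t\ge4,\ x>0\}$, the functions $\tilde u_x-\hat v$ and $\tilde u_t+M\hat v$ are $O(\eta e^{-\nu x})$ together with $N$ derivatives in $x$. By \eqref{e:J}, we may therefore replace $\tilde u_x$, $\tilde u_t$ by $\hat v$, $-M\hat v$ in \eqref{e:comm}, at the cost $C\eta\|h\|_X$. The term of index $m$ becomes a combination, with bounded coefficients, of
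$$\partial_x^j\hat v\otimes\partial_x^lM^{m+1}f-\partial_x^jM\hat v\otimes\partial_x^lM^mf,\qquad j,l\le n-m .$$
These are combinations of the expressions in \eqref{e:II}. Hence $\kappa\le C\cV$.
\end{proof}

\subsection{The estimate at the boundary}

\begin{pro}\label{p:bdry}
There is $\kappa_0>0$ such that, if $\kappa+\cV\le\kappa_0$, every variation satisfies
$$\cN(h)+\|\chi h\|_Y+\sup_{t\le\tau}\|h(t)\|_1\le C\cI(h).$$
\end{pro}

\begin{proof}
The proof has six steps.
\begin{enumerate}
\item {\sl Reduction to a bound on $\cN$.} By \eqref{e:var} and Lemma \ref{l:grad},
$$|\cL(\chi h)|_N\le|M'(\hat v)\chi h-M'(\chi h)\hat v|_N+C(\mathbf 1_{t\le3}+e^{-\nu x})\mathbf 1_{t,x\ge2}|h|_{N+1}.$$
Since $\nu\ge2/T$, \eqref{e:source} and \eqref{e:int} give, for $\omega\le1$,
\begin{equation}\label{e:weighted}
\big\|\omega|\cL(\chi h)|_N\big\|\le C\Big(\cV\|\chi h\|_Y+\cI(h)+\cN(h)\sup_{x>0}\omega(x)e^{-x/T}\Big).
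\end{equation}
Taking $\omega=1$, we find $\|\chi h\|_Y\le C(\cI(h)+\cN(h))$. By \eqref{e:lift4}, the same bound holds for $\int_{t-1}^t\|h\|_1$, and then for $\|h(t)\|_1$ by \eqref{e:short}. So it is enough to prove $\cN(h)\le C\cI(h)$.

Suppose that this fails for every choice of $\kappa_0$ and $C$. Then there is a sequence of triples $(\tau,u,h)$ with
$$\cN(h)=1,\qquad \kappa+\cV+\cI(h)\to0.$$
We omit the index of the sequence, and $o(1)$ and $\limsup$ refer to it. Let $k_i$ and $\cR$ be given by Proposition \ref{p:lift} for $\chi h$. Add $C|\chi h-\cJ(\chi h)|_{N+1}$ to $\cR$, so that \eqref{e:lift2} holds with $\chi h$ in place of $\cJ(\chi h)$. Use \eqref{e:lift3}, \eqref{e:J} and \eqref{e:weighted} with $\omega=\min\{1,e^{(x-y)/T}\}$. Uniformly in $y\ge0$, we get
\begin{equation}\label{e:tail}
\iint_{x>y}\cR\le Ce^{-y/T}+o(1).
\end{equation}

\item {\sl The non characteristic families.} Let $F_i(y)=\int_0^\tau|k_i(t,y)|\,dt$, so that $F_i(0)\le C$. Integrate \eqref{e:balance} over $0<x<y$ if $\lambda_i>0$, and over $x>y$ if $\lambda_i<0$. This gives
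\begin{equation}\label{e:nonchar}
F_i(y)\le C\quad(\lambda_i>0),\qquad F_i(y)\le Ce^{-y/T}+o(1)\quad(\lambda_i<0).
\end{equation}

\item {\sl The characteristic family.} Suppose that $\lambda_i=0$, and drop the index $i$. Write $p^0(\zeta)=-\zeta G(\zeta)$, so that $G(0)>0$. The function $k'=G(S)k$ is a packet with defect at most $C\cR$. Hence \eqref{e:balance} gives
$$-\int_0^\tau q(k')(t,y)\,dt\le C\iint_{x>y}\cR.$$
In the notation \eqref{e:sigma}, $k'=G(\sigma)k+O(|e|)$. So the unit vectors $k/|k|$ and $k'/|k'|$ differ by $O(|e|/|k|)$. Since $k_x=-Sk'+O(\eta|k|+\cR)$, we obtain
$$|k|_x\le-q(k')+C\Big(\sqrt{|k|D(k)}+\eta|k|+\cR\Big).$$
Let $\Delta(x)=\int_0^\tau D(k)\,dt$. By \eqref{e:mass}, $\int_0^\infty\Delta\le C$. Integrating the last inequality and using \eqref{e:tail},
\begin{equation}\label{e:F}
F(y)\le C+o(1)\,y+C\int_0^y\big(\sqrt{F\Delta}+\eta F\big)dx.
\end{equation}
Since $C\sqrt{F\Delta}\le F/(4T)+C'\Delta$, Gronwall's lemma gives $F(y)\le Ce^{y/(2T)}$ for all large indices.

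Pass to a subsequence along which $\Delta\,dx$ converges weakly$^*$ to a finite measure $\mu$ on $[0,\infty)$. For $y_0<y$, \eqref{e:F} gives
$$\limsup\max_{[0,y]}F\le C+C\limsup\Big(\int_0^y\sqrt\Delta\Big)^2\le C\big(1+y_0+y\,\mu([y_0,\infty))\big).$$
Here $y_0$ is arbitrary. Together with \eqref{e:nonchar}, this shows that in all cases
\begin{equation}\label{e:growth}
\sum_iF_i(y)\le Ce^{y/(2T)},\qquad \lim_{y\to\infty}\frac{\Theta(y)}y=0,
\end{equation}
where $\Theta(y)=1+\limsup\max_{[0,y]}\sum_iF_i$. By \eqref{e:lift2} for $j=0,1$, and by \eqref{e:int} and \eqref{e:short} where $\chi\neq1$,
\begin{equation}\label{e:strip}
\limsup\int_0^\tau\!\!\int_y^{y+1}|h|_1\,dx\,dt\le C\Theta(y+1).
\end{equation}

\item {\sl Passage to the limit.} Let $\check h=\varphi(t-1)h$, extended by zero to $t<0$. For each element of the sequence choose any measurable $\psi:[0,\tau]\to[-1,1]$, and consider
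\begin{equation}\label{e:H}
(t,x)\mapsto\int_0^\tau\psi(s)\check h(s+t,x)\,ds,\qquad t\le0,\ x\ge0.
\end{equation}
By \eqref{e:strip}, these functions are bounded in $L^\infty_tW^{1,1}(0,y)$ for every $y$. Their traces on $x=0$ tend to zero uniformly.

The coefficients of the linearized equation, written in the form \eqref{e:lin}, are within $O(\eta)$ of constants. Hence the functions \eqref{e:H} solve
\begin{equation}\label{e:const}
H_t+a_0H_x=b_0H_{xx}
\end{equation}
up to a term $f_x+g$, where $f,g\to0$ in $L^\infty_tL^1(0,y)$. In particular they are uniformly Lipschitz in $t$ with values in $W^{-1,1}(0,y)$. So a subsequence converges in $C([-y,0];L^1(0,y))$ for every $y$.

The limit $H$ satisfies $|H(t,x)|\le C\Theta(x+1)$. It solves \eqref{e:const} against all test functions that vanish on $x=0$. Thus its mollifications in time are smooth solutions with $H(t,0)=0$.

\item {\sl The limit vanishes.} We first show that $H$ does not depend on $t$. For this we may assume that $H$ is smooth. Let $Q_L=(-L,0)\times(0,L)$, with $L\ge1$. Local parabolic estimates, with Poincar\'e's inequality near $x=0$, and then the energy estimate with a cutoff, give
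$$\iint_{Q_L}|H_t|^2\le C\iint_{Q_{2L}}|H_x|^2\le\frac CL\iint_{Q_{4L}}|H|^2 .$$
The time derivatives of $H$ solve the same problem. Hence $\iint_{Q_L}|\partial_t^5H|^2\le C/L$, and $H$ is a polynomial in $t$. Being bounded in $t$, it is constant in $t$.

Thus $b_0H''=a_0H'$. Since $H$ grows sublinearly, $H'(0)$ lies in the stable space of $b_0^{-1}a_0$. So $H$ converges exponentially to a limit $H_\infty$. Multiplying the equation by $H$ and integrating,
\begin{equation}\label{e:energy}
\tfrac12\langle a_0H_\infty,H_\infty\rangle=-\int_0^\infty\langle b_0H',H'\rangle\,dx.
\end{equation}

By Lemma \ref{l:ode}, $R_i^0=r_i+G_i\,p_i^0$ with $G_i$ holomorphic. Therefore
$$\chi h=\sum_i(k_i)_0\,r_i+\partial_x\sum_i\big(G_i(S_i)k_i\big)_0+O\Big(\eta\sum_i|k_i|+\cR\Big).$$
Let $\lambda_j<0$. Take the product with $r_j$, average over $y<x<2y$, and integrate in time against $\psi$. By \eqref{e:nonchar}, for $y\ge3$,
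$$\Big|\frac1y\int_y^{2y}\langle r_j,H\rangle\,dx\Big|\le Ce^{-y/T}+C\frac{\Theta(2y)}y .$$
Letting $y\to\infty$, we get $\langle r_j,H_\infty\rangle=0$. So the left hand side of \eqref{e:energy} is nonnegative. Hence $H'=0$ and $H=0$.

\item {\sl Conclusion.} Let $I\subset\R_+$ be a bounded interval, and take for $\psi(s)$ the sign of a component of $\int_I\check h(s,x)\,dx$. Steps 4 and 5 at $t=0$ show that $\int_0^\tau|\int_I\check h\,dx|\,dt\to0$.

Divide $(0,y)$ into short intervals. Poincar\'e's inequality and \eqref{e:strip} then give $\int_0^\tau\int_0^y|h|\to0$ for every $y$. On the other hand, \eqref{e:lift2} and \eqref{e:growth} give $\iint_{x>y}e^{-x/T}|h|\le Ce^{-y/(2T)}$ for $y\ge3$. Hence $\cN(h)\to0$, a contradiction.\qedhere
\end{enumerate}
\end{proof}

\subsection{Total variation and stability}\label{ss:end}
We can now close the estimates. We state them for an arbitrary $\ee$.

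\begin{teo}\label{t:bv}
Let Hypotheses \ref{h:sym} and \ref{h:hyp} hold. There are $\delta_0,C,\beta>0$ such that, for every $\ee>0$ and $d\in\cD_\ee(\delta_0)$, problem \eqref{e:main} has a unique global solution. For all $t>0$,
\begin{equation}\label{e:bv}
\|u^\ee_x(t)\|_1+\|u^\ee_t(t)\|_1+\ee\|u^\ee_{xx}(t)\|_1\le CV_\ee(d).
\end{equation}
If $\hat u^\ee$ is the solution with datum $\hat d\in\cD_\ee(\delta_0)$, then
\begin{equation}\label{e:stab}
\|u^\ee(t)-\hat u^\ee(t)\|_1\le C\big(\|u_0-\hat u_0\|_1+\|u_b-\hat u_b\|_1+\ee\|u_b'-\hat u_b'\|_1\big).
\end{equation}
If moreover $d=\hat d$ on $(x_1,x_2)$, and $y\ge0$ satisfies $r:=\min\{y-x_1,x_2-y\}-\beta t>0$, then
\begin{equation}\label{e:speed}
\int_0^\infty e^{-|x-y|/\ee}|u^\ee-\hat u^\ee|(t,x)\,dx\le C\ee\,e^{-r/\ee}.
\end{equation}
\end{teo}

\begin{proof}
Take $\ee=1$, and take $\kappa_0$ so small that all the previous results apply. We show by induction on the integer $\tau\ge4$ that $\kappa(\tau)+\cV(\tau)\le\kappa_0$. For $\tau=4$ we have $\cJ h=0$, so $\kappa=0$. Also $\cV\le C\delta_0$, by Lemma \ref{l:local} and \eqref{e:int}.

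Assume the claim for $\tau$. Proposition \ref{p:bdry}, applied to $w$, gives
$$\cW+\sup_{t\le\tau}\|w(t)\|_1\le CV.$$
Then Lemma \ref{l:grad} and \eqref{e:mass} give $\int_{t-1}^t\|v\|_{L^1(3,\infty)}\le CV$ for $4\le t\le\tau$. The ordinary differential equation $bv_x=av+w$ extends this bound to $(0,\infty)$. Since $v_t=w_x$, \eqref{e:short} yields $\|v(t)\|_1\le CV$. The same differential equation then bounds $\|v_x(t)\|_1$. Thus \eqref{e:bv} holds up to time $\tau$.

It follows that $\sup|u|\le C\delta_0$. Lemmas \ref{l:local} and \ref{l:source} now give $\kappa(\tau)+\cV(\tau)\le C\delta_0$.

Extend the solution to $\tau+1$. By Lemma \ref{l:local}, \eqref{e:short} and the interior estimates, $\cV(\tau+1)\le C'\delta_0$. For $\tau\le t\le\tau+1$, by \eqref{e:comm}, \eqref{e:J} and \eqref{e:lift4} on $[0,\tau]$,
$$\big\|[\cL,M^j]\cJ h(t)\big\|_1\le C'\delta_0\|h(t-T)\|_1\le C''\delta_0\|h\|_X.$$
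So $\kappa(\tau+1)+\cV(\tau+1)$ is at most a constant independent of $\tau$ times $\delta_0$. If $\delta_0$ is small, the induction is complete.

To prove \eqref{e:stab}, join $d$ to $\hat d$ by a segment. The derivative of the solution along the segment is a variation with datum $\hat d-d$. Apply \eqref{e:short} and Proposition \ref{p:bdry} to it, and integrate along the segment.

Finally, iterate \eqref{e:short} for $u-\hat u$ with $\omega=e^{-|x-y|}$. For a suitable $\beta\ge1$, the initial data contribute at most $Ce^{\beta t-\min\{y-x_1,x_2-y\}}$. The boundary data agree up to the time $t_1=\max\{0,-x_1\}$, so they contribute at most $Ce^{\beta(t-t_1)-y}$. Both terms are bounded by $Ce^{-r}$.
\end{proof}

\section{Convergence and characterization of the hyperbolic limit}\label{s:lim}

From now on we assume, as we may, that $\beta\ge1+\max_i|\lambda_i|$.

\subsection{Preliminary results}

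\subsubsection{The Riemann solver and the boundary Riemann solver}
A \emph{profile with speed $\sigma$} is a solution of $b(W)W''=(a(W,W')-\sigma)W'$.

\begin{say}\label{d:fan}
A \emph{fan} from $u^-$ to $u^+$ consists of a Lipschitz curve $\gamma:[0,L]\to\R^N$ from $u^-$ to $u^+$, a nondecreasing function $\sigma:[0,L]\to[-\beta,\beta]$ and an open set $O\subset(0,L)$, such that:
\begin{enumerate}
\item on each component of $O$, $\sigma$ is constant and $\gamma$ is an increasing reparameterization of a profile on $\R$ with speed $\sigma$;
\item $(a(\gamma,0)-\sigma)\gamma'=0$ a.e.\ outside $O$.
\end{enumerate}
A \emph{boundary fan} from $\bar u_b$ to $\bar u_0$ is a fan with $\sigma\ge0$ and $\gamma(L)=\bar u_0$, together with a profile $W$ on $[0,\infty)$ with speed $0$, such that $W(0)=\bar u_b$ and $W(\infty)=\gamma(0)$.

The \emph{size} is at most $\delta$ if $\sup|\gamma|$, the length of $\gamma$, and $\sup|W'|$ and $\TV W$ for every profile involved, are at most $\delta$. The function associated with the fan is
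\begin{equation}\label{e:fan}
u(t,x)=\gamma\big(\mathrm{meas}\{s:\ \sigma(s)<x/t\}\big).
\end{equation}
\end{say}

We use the following result. It concerns only ordinary differential equations, and does not rely on Hypotheses 4, 6 and 7 of \cite{BS}.

\begin{pro}[\cite{Bi}, {\cite[Section 3.2]{BS}}]\label{p:BS}
Let Hypotheses \ref{h:sym} and \ref{h:hyp} hold, and let $\delta$ be small. Any two states of modulus at most $\delta$ are joined by a fan and by a boundary fan, both of size $O(\delta)$.
\end{pro}

We indicate the correspondence with the notation of \cite{BS}. The curve $\gamma$ is obtained by joining the curves $u_i$ of the fixed points $(u_i,v_i,\sigma_i)$, run from the left state to the right state. The set $O$ is $\{v_i\ne0\}$. Almost everywhere on $\{v_i=0\}$ one has $\phi_i=v_i'=0$. At $v_i=0$, the invariance of the center manifold reads $(A-\sigma_iE)\tilde r_i=\phi_iB\tilde r_i$. This gives the second condition in Definition \ref{d:fan}.

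The boundary fan is the one determined by $\bar u_b=\phi(\bar u_0,s_1,\dots,s_N)$. For the characteristic family, $\gamma$ contains the part of $u_k$ up to $\underline s$. The profile $W$ is the sum of the center, stable and perturbation components.

\subsubsection{Properties of the limit points}
Let $\cS_t^\ee d$ be the function equal to $u^\ee(t,x)$ for $x>0$ and to $d(x-t)$ for $x<0$. It is the datum from which the solution restarts at time $t$. Fix an ultrafilter $\mathcal U$ on $(0,1)$ that converges to $0$. By \eqref{e:bv} and Helly's theorem, if $d\in\cD(\delta)$ and $\delta$ is small, the limit
$$\cS_td=\lim_{\mathcal U}\cS_t^\ee d_\ee$$
exists in $L^1_{loc}$. To prove convergence as $\ee\to0^+$, it is enough to show that $\cS$ does not depend on $\mathcal U$.

\begin{lem}\label{l:limit}
There is $\delta_1>0$ such that the following holds for $d,\hat d\in\cD(\delta_1)$.
\begin{enumerate}
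\item If $d^\ee\in\cD_\ee(\delta_1)$ and $d^\ee\to d$ in $L^1_{loc}$, then $\lim_{\mathcal U}\cS_t^\ee d^\ee=\cS_td$.
\item $\|\cS_td-\cS_s\hat d\|_1\le C(\|d-\hat d\|_1+|t-s|)$. If $d\in\cD(\delta)$ with $C\delta\le\delta_1$, then $\cS_td\in\cD(C\delta)$ and $\cS_s\cS_td=\cS_{s+t}d$.
\item If $d=\hat d$ on $(x_1,x_2)$, then $\cS_td=\cS_t\hat d$ on $(x_1+\beta t,x_2-\beta t)$.
\item Let $I=(x_1,x_2)\subset\R_+$, let $c$ be a value of $d$ on $I$, and let $U^\flat$ solve $U_t+a(c,0)U_x=0$ with $U(0)=d$. Then
$$\int_{x_1+\beta t}^{x_2-\beta t}|\cS_td-U^\flat(t)|\,dx\le Ct\,\big(\TV(d;I)\big)^2.$$
\end{enumerate}
\end{lem}

\begin{proof}
For the first point, let $\hat d^\ee$ equal $d^\ee$ on $|x|<R$ and $d_\ee$ on $|x|>R+1$, with a smooth cutoff in between. If $\delta_1$ is small, then $\hat d^\ee\in\cD_\ee(\delta_0)$. Compare $\hat d^\ee$ with $d_\ee$ by \eqref{e:stab}, and with $d^\ee$ by \eqref{e:speed}. Since $R$ is arbitrary, the claim follows.

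The bounds in the second point, and the third point, follow from Theorem \ref{t:bv}. For the semigroup property, apply \eqref{e:short} to $u_t$. This gives $t_\ee\in[t,t+\ee]$ with $\ee\|u^\ee_{tx}(t_\ee)\|_1\le C\delta$. Differentiating the equation in $x$, we see that $\cS^\ee_{t_\ee}d_\ee\in\cD_\ee(C\delta)$. These data converge to $\cS_td$ along $\mathcal U$, which is all that the proof of the first point requires.

For the last point, by the third point we may assume that $d$ is constant on each side of $I$, with $\TV d=\TV(d;I)=:V$. By \eqref{e:bv}, $|u^\ee-c|+\ee|u_x^\ee|\le CV$. Hence
$$\|u^\ee_t+a(c,0)u^\ee_x-\ee b(c)u^\ee_{xx}\|_1\le CV^2$$
at every time. Pass to the limit in distributions and integrate along the characteristics of $a(c,0)$.
\end{proof}

The second point implies the error formula of \cite[Theorem 2.9]{Br}. If $\delta$ is small and $U:[0,t]\to\cD(\delta)$ is Lipschitz for the $L^1$ distance, then
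\begin{equation}\label{e:error}
\|U(t)-\cS_tU(0)\|_1\le C\int_0^t\liminf_{r\to0^+}\frac{\|U(s+r)-\cS_rU(s)\|_1}r\,ds.
\end{equation}

\subsection{The limit for data with a single jump}

\begin{lem}\label{l:jump}
Let a boundary fan of small size join $\bar u_b$ to $\bar u_0$. Let $d=\bar u_b$ on $x<0$ and $d=\bar u_0$ on $x>0$. Then $\cS_td$ is given by \eqref{e:fan} for all $t,x>0$.

Similarly, let $d$ have a single jump at $x_0>0$, whose two states are joined by a fan of small size. Then for $t<x_0/\beta$ the function $\cS_td$ is given by \eqref{e:fan}, centered at $x_0$.
\end{lem}

\begin{proof}
We treat both cases together, with $x_0=0$ in the first.
\begin{enumerate}
\item {\sl Exact solutions.} Let $W$ be a profile of the fan and let $\bar x>0$. Then $W((x-\bar x-\sigma t)/\ee)$ solves the equation in \eqref{e:main}. The profile equation gives $|W''|+|W'''|\le C|W'|$, so the datum of this solution satisfies $V_\ee\le C\,\TV W$. By points 1 and 3 of Lemma \ref{l:limit}, for small times $\cS$ moves a jump from $W(-\infty)$ to $W(\infty)$ at $\bar x$ with speed $\sigma$.

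In the same way, the steady solution $W(x/\ee)$ shows that $\cS$ leaves unchanged a jump from $\bar u_b$ to $\gamma(0)$ at $x=0$.

\item {\sl A piecewise constant approximation.} Given $\alpha>0$, select finitely many components of $O$ so that the remaining ones have total measure less than $\alpha/3$. There is then a partition $0=s_0<\dots<s_n=L$ whose cells are either selected components or have length at most $\alpha$. Let $\sigma_j$ be the value of $\sigma$ at the midpoint of the $j$-th cell.

Choose $x_0<x_1<\dots<x_n<x_0+\alpha$. Let $U(t)$ be piecewise constant, with a jump from $\gamma(s_{j-1})$ to $\gamma(s_j)$ at $x_j+\sigma_jt$, and equal to $d$ on $x<0$. In the time interval under consideration, these fronts meet neither each other nor the boundary. As $\alpha\to0$, $U(0)$ tends to $d$ and $U(t)$ tends to \eqref{e:fan}, in $L^1$.

\item {\sl The error.} By point 3 of Lemma \ref{l:limit}, the integrand in \eqref{e:error} can be estimated one jump at a time. By Step 1, the boundary and the selected cells contribute nothing.

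For any other cell, let $J_j=\gamma(s_j)-\gamma(s_{j-1})$. By point 4 of Lemma \ref{l:limit}, its contribution is at most
$$C|J_j|^2+C\big|(a(\gamma(s_j),0)-\sigma_j)J_j\big|.$$
By the second condition in Definition \ref{d:fan}, this is at most
$$C\int_{s_{j-1}}^{s_j}\big(\alpha+\sigma(s_j)-\sigma(s_{j-1})+\mathbf 1_O\big)ds,$$
where $C$ may depend on the fan. The sum over these cells is $O(\alpha)$. Hence $\|U(t)-\cS_tU(0)\|_1\le C\alpha t$, and we let $\alpha\to0$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The limit for data with small total variation}

\begin{teo}\label{t:conv}
Let Hypotheses \ref{h:sym} and \ref{h:hyp} hold. There is $\delta>0$ with the following property. Let $d\in\cD(\delta)$, and let $d^\ee\in\cD_\ee(\delta_1)$ converge to $d$ in $L^1_{loc}$, for instance $d^\ee=d_\ee$. Then, for every $t\ge0$, the corresponding solutions $u^\ee(t)$ of \eqref{e:main} converge in $L^1_{loc}([0,\infty))$ as $\ee\to0^+$.

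The limit is the restriction of $\cS_td$ to $x>0$, and it depends only on $d$. Its total variation is at most $C\,\TV d$, and $\cS$ has the properties listed in Lemma \ref{l:limit}.
\end{teo}

\begin{proof}
Let $\cS$ and $\cS'$ come from two ultrafilters. By \eqref{e:error} with $U(s)=\cS'_sd$, it suffices to show that $\|\cS_rd-\cS'_rd\|_1=o(r)$ as $r\to0^+$, for every $d\in\cD(C\delta)$.

Given $\alpha>0$, choose $0=x_0<\dots<x_n<x_{n+1}=\infty$ such that the variation of $d$ on each open interval $(x_j,x_{j+1})$ is at most $\alpha$. By point 4 of Lemma \ref{l:limit}, the intervals $(x_j+\beta r,x_{j+1}-\beta r)$ contribute at most $C\alpha r$ in total.

Let $d^j$ be the function with a single jump at $x_j$, from $d(x_j-)$ to $d(x_j+)$. On $|x-x_j|<2\beta r$, the $L^1$ distance between $d$ and $d^j$ is $o(r)$. By points 2 and 3 of Lemma \ref{l:limit}, on $|x-x_j|<\beta r$ we may replace $\cS_rd$ and $\cS_r'd$ by $\cS_rd^j$ and $\cS'_rd^j$, with an error $o(r)$. For small $r$ these two functions coincide, by Proposition \ref{p:BS} and Lemma \ref{l:jump}. Since $\alpha$ is arbitrary, the proof is complete.
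\end{proof}

\begin{rem}\label{r:cauchy}
Theorems \ref{t:bv} and \ref{t:conv} also hold for the Cauchy problem with initial datum $d$. To see this, solve \eqref{e:main} with datum $d(\cdot-R)$ and translate back, which gives a solution $u^{\ee,R}$ on $x>-R$. By \eqref{e:short} and \eqref{e:bv}, $\int_t^{t+\ee}\sup_x|u_t^{\ee,R}|\le C$. So the proof of \eqref{e:speed} applies to $u^{\ee,R'}-u^{\ee,R}$ on $x>-R$, for every $R'>R$.

Hence $u^{\ee,R}$ converges as $R\to\infty$ to the solution on the line, which inherits \eqref{e:bv}, \eqref{e:stab} and \eqref{e:speed}. On compact subsets of $\{x>-R+\beta t\}$, this solution differs from $u^{\ee,R}$ by a quantity that vanishes with $\ee$.
\end{rem}

\subsection{The boundary Riemann problem}
Constant data $\bar u_b\ne\bar u_0$ are incompatible at the corner. The next lemma shows that the equation regularizes them in a time of order $\ee$.

\begin{lem}\label{l:corner}
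Let $A(u,p)$ be affine in $p$, and let $\ee=1$. There is $t_0>0$ such that, if $|\bar u_b|,|\bar u_0|\le\delta$ and $\delta$ is small, problem \eqref{e:main} with these constant data has a solution on $(0,t_0]$. It is bounded, it is smooth for $t>0$, and
$$|\partial_x^j(u(t_0,x)-\bar u_0)|\le C|\bar u_b-\bar u_0|(1+x)^{-2},\qquad j\le3.$$
It is unique among the solutions for which the norm $\|u-\bar u_0\|_\sharp$ defined below is small.
\end{lem}

\begin{proof}
For $0<t\le t_0$ and $x\ge0$, let $z^{t,x}(s,y)=z(ts,x+\sqrt t\,y)$, defined for $1/2\le s\le1$, $|y|\le1$, $x+\sqrt t\,y\ge0$. With parabolic H\"older norms, set
$$\|z\|_\sharp=\sup_{t,x}\,(1+x/\sqrt t)^2\|z^{t,x}\|_{C^{5/2}},\qquad \|g\|_\flat=\sup_{t,x}\,(\sqrt t+x)^2\|g^{t,x}\|_{C^{1/2}}.$$
Consider $z_t-b_0z_{xx}=g$, with $z(0,x)=0$ and $z(t,0)=\bar u_b-\bar u_0$. Splitting the integral at $y=x/2$, one checks that
$$\int_0^t\!\!\int_0^\infty\frac{e^{-c(x-y)^2/(t-s)}}{\sqrt{t-s}\,(\sqrt s+y)^2}\,dy\,ds\le C(1+x/\sqrt t)^{-2}.$$
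So the Gaussian bounds and the local Schauder estimates give
$$\|z\|_\sharp\le C\big(|\bar u_b-\bar u_0|+\|g\|_\flat\big).$$
By scaling, $C$ does not depend on $t_0$.

The function $u=\bar u_0+z$ solves \eqref{e:main} when
$$g=(b(\bar u_0+z)-b_0)z_{xx}-a(\bar u_0+z,z_x)z_x.$$
Since $a$ is affine in $z_x$, the map $z\mapsto g$ has Lipschitz constant $C(\delta+R+\sqrt{t_0})$ on the ball $\|z\|_\sharp\le R$, and it vanishes at $z=0$. For small $\delta$, $R$ and $t_0$, the contraction principle gives a unique solution in this ball, with $\|z\|_\sharp\le C|\bar u_b-\bar u_0|$. Higher order local estimates near $t=t_0$ give the bound on the derivatives.
\end{proof}

We can now state the unconditional form of Theorems 3.1 and 3.2 of \cite{BS}.

\begin{teo}\label{t:riemann}
Let Hypotheses \ref{h:sym} and \ref{h:hyp} hold, the boundary being characteristic or not. There is $\delta>0$ such that the following holds whenever $|\bar u_b-u_*|,|\bar u_0-u_*|\le\delta$. Let $u^\ee$ be either
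\begin{enumerate}
\item the solution of \eqref{e:main} with $u_b\equiv\bar u_b$ and $u_0\equiv\bar u_0$ given by Lemma \ref{l:corner}, if $A$ is affine in its second argument; or
\item for a general $A$, the solution with any data in $\cD_\ee(\delta_1)$ that converge to these constants in $L^1_{loc}$.
\end{enumerate}
Then $u^\ee$ exists for all times. For every $t>0$, as $\ee\to0^+$, $u^\ee(t)$ converges in $L^1_{loc}([0,\infty))$ to the function \eqref{e:fan} associated with the boundary fan of \cite{BS}. In particular, the trace of the limit on $x=0$ is $\gamma(\mathrm{meas}\{\sigma=0\})$.
\end{teo}

\begin{proof}
The second case follows from Theorem \ref{t:conv}, Proposition \ref{p:BS} and Lemma \ref{l:jump}.

In the first case, $u^\ee(t,x)=u(t/\ee,x/\ee)$ for $t\le\ee t_0$, with $u$ as in Lemma \ref{l:corner}. The pair $(u^\ee(\ee t_0),\bar u_b)$ is a datum in $\cD_\ee(C\delta)$, and it converges to the constant data. We restart from it and apply the second case. By \eqref{e:bv}, the time shift $\ee t_0$ does not affect the limit.
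\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} F. Ancona, S. Bianchini, Vanishing viscosity solutions of hyperbolic systems of conservation laws with boundary, in \emph{WASCOM 2005}, World Scientific, 2006.
\bibitem{AMS} F. Ancona, A. Marson, L. V. Spinolo, Existence of vanishing physical viscosity solutions of characteristic initial-boundary value problems for systems of conservation laws, arXiv:2401.14865.
\bibitem{BSZ} S. Benzoni-Gavage, D. Serre, K. Zumbrun, Alternate Evans functions and viscous shock waves, \emph{SIAM J. Math. Anal.} 32 (2001).
\bibitem{Bi} S. Bianchini, On the Riemann problem for non-conservative hyperbolic systems, \emph{Arch. Ration. Mech. Anal.} 166 (2003).
\bibitem{BB} S. Bianchini, A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, \emph{Ann. of Math.} 161 (2005), 223--342.
\bibitem{BS} S. Bianchini, L. V. Spinolo, The boundary Riemann solver coming from the real vanishing viscosity approximation, \emph{Arch. Ration. Mech. Anal.} 191 (2009), 1--96. Numbering as in arXiv:math/0605575.
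\bibitem{BS2} S. Bianchini, L. V. Spinolo, Characteristic boundary layers for mixed hyperbolic-parabolic systems in one space dimension, and applications to the Navier--Stokes and MHD equations, \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{Br} A. Bressan, \emph{Hyperbolic Systems of Conservation Laws. The One-Dimensional Cauchy Problem}, Oxford University Press, 2000.
\bibitem{CKV} G. Chen, M.-J. Kang, A. F. Vasseur, From Navier--Stokes to BV solutions of the barotropic Euler equations, preprint, 2024.
\bibitem{CDK} S. Cho, H. Dong, S. Kim, Global estimates for Green's matrix of second order parabolic systems with application to elliptic systems in two dimensional domains, \emph{Potential Anal.} 36 (2012).
\bibitem{Gi} M. Gisclon, \'Etude des conditions aux limites pour un syst\`eme strictement hyperbolique, via l'approximation parabolique, \emph{J. Math. Pures Appl.} 75 (1996).
\bibitem{Gl} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, \emph{Comm. Pure Appl. Math.} 18 (1965).
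\bibitem{GG} E. Grenier, O. Gu\`es, Boundary layers for viscous perturbations of noncharacteristic quasilinear hyperbolic problems, \emph{J. Differential Equations} 143 (1998).
\bibitem{HJ} B. Haspot, A. Jana, Vanishing viscosity limit for $n\times n$ hyperbolic system of conservation laws in 1-d with nonlinear viscosity: Part-I Uniform BV estimates, arXiv:2512.15620.
\bibitem{HKLO} X. Huang, M.-J. Kang, H. Lee, H. Oh, Long-time dynamics toward a generic composite wave for the inflow problem of the Navier--Stokes--Fourier system, arXiv:2608.23186.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, American Mathematical Society, 1968.
\bibitem{LZ} T.-P. Liu, Y. Zeng, Large time behavior of solutions for general quasilinear hyperbolic-parabolic systems of conservation laws, \emph{Mem. Amer. Math. Soc.} 125 (1997).
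\bibitem{MV} J. Meng, A. F. Vasseur, Weak-BV stability and inviscid limits for barotropic flows with outflow boundary conditions, arXiv:2610.07574.
\bibitem{Ro} F. Rousset, Characteristic boundary layers in real vanishing viscosity limits, \emph{J. Differential Equations} 210 (2005).
\bibitem{Sch} W. Schlag, Schauder and $L^p$ estimates for parabolic systems via Campanato spaces, \emph{Comm. Partial Differential Equations} 21 (1996).
\bibitem{Sp} L. V. Spinolo, Vanishing viscosity solutions of a $2\times2$ triangular hyperbolic system with Dirichlet conditions on two boundaries, \emph{Indiana Univ. Math. J.} 56 (2007).
\end{thebibliography}
\end{document}
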